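# Metropolis–Hastings for Bayesian Community Detection from Every Initialization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the single-flip Metropolis–Hastings algorithm for a two-community stochastic block model in which the signal strength is integrated out. Suppose the signal-to-noise ratio is any constant above the Kesten–Stigum threshold and the average degree satisfies $1\ll d=n^{o(1)}$. We prove that from every initial state, within $n^{3+\delta}$ steps, the chain attains the Bayes-optimal risk and comes within relative entropy $o(n)$ of the posterior. Above the exact recovery threshold it mixes in total variation in polynomial time, again from every initial state and without tempering. The integration is essential: at large signal-to-noise ratio, the chain that is given the true parameters can be trapped for an exponentially long time.

## 1 Introduction

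A standard way to fit a Bayesian block model is to integrate out the connectivity parameters and update one label at a time. The basic question about this algorithm is whether it finds the posterior by itself whenever the communities can be detected. For two communities, detection is possible exactly above the Kesten–Stigum threshold $\lambda=1$ [18, 22], where $\lambda$ is the signal-to-noise ratio. Decelle et al. [10] predicted that Monte Carlo methods are optimal there. The obstacle to a proof is that, among labelings uncorrelated with the truth, the posterior looks like a low-temperature spin glass as soon as $\lambda>1$.

Earlier guarantees avoid this obstacle by a strong signal, a good initialization or a modified temperature. Jerrum and Sorkin [13] require a signal polynomial in $n$. Zhuo and Gao [28] prove rapid mixing in the exact recovery regime $\lambda^2\gtrsim\log n$, where the posterior is essentially a point mass. Their chain must start from a labeling correlated with the truth, and near the threshold it targets a power of the posterior. Liu et al. [17] allow any start and obtain a positive correlation when $\lambda$ is a large constant, at a temperature higher than that of the posterior. They leave optimal recovery open. For the Gaussian analogue, Rajaraman and Wu [25] analyze an auxiliary chain, Bandeira et al. [3] assume strong side information, and Montanari and Wu [21] and Li [16] build samplers from message passing and Thouless–Anderson–Palmer (TAP) approximations.

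This paper shows that integrating out the signal strength removes the obstacle. For every $\lambda>1$ and every initial state, the single-flip chain reaches the Bayes-optimal risk in polynomial time and approximates the posterior in relative entropy per node. In the exact recovery regime it mixes in total variation from every initial state. With known parameters, the first statement is false for large $\lambda$.

The reason is that the fitted signal strength acts as an inverse temperature chosen by the current labeling, much as in multicanonical sampling [5]. A trap must therefore solve the TAP equations and also a likelihood equation for its own temperature. Our main finding is that this joint system has no spurious stable solution at any $\lambda>1$. Only the Bayes solution and the uninformative solution remain, and we show that the chain cannot stay at the latter.

Several tools come from earlier work. Local stationarity is the framework of [17]. Starting belief propagation from a configuration comes from tree reconstruction [19]; compare also the work on the high-temperature spin glass in [23]. The count of TAP solutions goes back to Bray and Moore [7]. Fan, Mei and Montanari [12] used it for solutions of low free energy at large $\lambda$.

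**Organization.** Section 2 sets up the model and the statistical benchmark. Section 3 states the algorithm and the results. Section 4 contains the proofs.

**Notations.** For $f,g\in\mathbb R^n$ we write $\langle f\rangle=n^{-1}\sum_i f_i$ and $\langle f,g\rangle=\langle fg\rangle$. Products and functions of vectors act coordinatewise. We use $\|\cdot\|$ for the Euclidean or operator norm, $\operatorname{tr}$ for the trace divided by $n$, $D(\cdot\|\cdot)$ for relative entropy and $\operatorname{Ent}$ for Shannon entropy. The letter $\xi$ denotes an independent standard normal variable or vector. The constants $C,c>0$ may change from line to line, and may depend on $\lambda$ when $\lambda$ is fixed.

## 2 Bayesian Community Detection

### 2.1 Problem formulation

The true labels $Z^*$ are uniform on $\{\pm1\}^n$. Given $Z^*$, the entries $A_{ij}$, $i<j$, of the adjacency matrix are independent Bernoulli variables, with mean $p$ if $Z_i^*=Z_j^*$ and mean $q<p$ otherwise. Put
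$$
d=\frac{n(p+q)}2,\qquad \lambda=\sqrt d\,\frac{p-q}{p+q},\qquad I=-2\log\left(\sqrt{pq}+\sqrt{(1-p)(1-q)}\right).
$$
We assume $p\to0$ and $(p-q)/(p+q)\le\theta_0$ for a constant $\theta_0<1$. Then $nI\asymp\lambda^2$.

### 2.2 A Bayesian model for community detection

We treat $d$ as known and $\lambda$ as unknown. For a candidate value $\beta$ of $\lambda$, put $\theta=\beta/\sqrt d$ and $\theta'=\theta d/(n-d)$. The likelihood relative to the Erdős–Rényi graph is
$$
L(Z,\beta)=\prod_{i<j}(1+\theta Z_iZ_j)^{A_{ij}}(1-\theta'Z_iZ_j)^{1-A_{ij}}.
$$
We use the independent priors
$$
Z\sim\mathrm{Unif}\{\pm1\}^n,\qquad \beta\sim\mathrm{Unif}[1,\theta_0\sqrt d].
$$
Thus $\beta$ is uniform over the range in which detection is possible. The posterior of the labels is $\Pi(Z)\propto\bar L(Z)$, where $\bar L(Z)$ is the prior average of $L(Z,\beta)$. Given $\beta$, the posterior is the Ising model
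$$
\Pi_\beta(Z)\propto\exp\Big(\sum_{i<j}(JA_{ij}-J')Z_iZ_j\Big),\qquad J'=\operatorname{atanh}\theta',\quad J=\operatorname{atanh}\theta+J'.
$$
In particular, $\Pi_\lambda$ is the true conditional law of $Z^*$ given $A$.

### 2.3 The Bayes-optimal risk

Let $\mathsf h(x)$ be the entropy of a sign with mean $\tanh x$, and define
$$
\psi(\gamma)=\mathbb E\tanh^2(\gamma+\sqrt\gamma\xi)=\mathbb E\tanh(\gamma+\sqrt\gamma\xi),\qquad \mathsf S(\gamma)=\mathbb E\,\mathsf h(\gamma+\sqrt\gamma\xi).
$$
We use the following results of Deshpande, Abbe and Montanari [11]. The function $\psi(\gamma)=\gamma-\gamma^2+O(\gamma^3)$ is increasing and strictly concave, and $\mathsf S'=-(1-\psi)/2$. For $\lambda>1$, let $Q_*$ be the unique positive solution of $Q=\psi(\lambda^2Q)$. If $\lambda$ is fixed and $d\to\infty$, then
$$
\frac1n\operatorname{Ent}(Z^*\mid A)\to\mathsf S_*:=\mathsf S(\lambda^2Q_*)-\frac{\lambda^2}4(1-Q_*)^2,\tag{1}
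$$
$$
\inf_{\widehat X}\ n^{-2}\,\mathbb E\|\widehat X(A)-Z^*Z^{*T}\|_F^2\to1-Q_*^2.\tag{2}
$$

## 3 Rapid mixing of a Metropolis–Hastings algorithm

### 3.1 A Metropolis–Hastings algorithm

Write $Z^{(i)}$ for $Z$ with its $i$th label flipped.

> **Algorithm 1.** Start from any $Z_0$. At each step, stay put with probability $1/2$. Otherwise choose $i$ uniformly and move from $Z$ to $Z^{(i)}$ with probability $\min\{1,\Pi(Z^{(i)})/\Pi(Z)\}$.

The acceptance probability is a ratio of one-dimensional integrals and does not involve $\lambda$. Let $\nu_t$ be the law of $Z_t$ given $A$ and $Z_0$. Let $\bar\nu_T=T^{-1}\sum_{t<T}\nu_t$ be the law at a uniformly chosen time.

### 3.2 Main results

**Theorem 3.1 (Optimality from every start).** *Fix $\lambda>1$ and $\delta>0$. Suppose $d\to\infty$, $d=n^{o(1)}$ and $T\ge n^{3+\delta}$. With probability tending to one over the data, the following hold uniformly over all $Z_0\in\{\pm1\}^n$.*

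*(a) $\sup_{t\ge T}D(\nu_t\|\Pi)=o(n)$ and $D(\bar\nu_T\|\Pi_\lambda)=o(n)$.*

*(b) $\mathbb E_{\bar\nu_T}\big||\langle Z,Z^*\rangle|-Q_*\big|=o(1)$, and*
$$
n^{-2}\big\|\mathbb E_{\bar\nu_T}[ZZ^T]-Z^*Z^{*T}\big\|_F^2\le1-Q_*^2+o(1).
$$

By (2), averaging $ZZ^T$ over a diverging number of independent runs gives an asymptotically optimal estimator. The range $\lambda>1$ is the whole range in which nontrivial estimation is possible. The initial state may depend on both $A$ and $Z^*$.

**Remark 3.1.** The degree may diverge arbitrarily slowly. By a diagonal argument, the theorem therefore holds for every fixed $d\ge d_0(\lambda,\delta,\varepsilon)$, with $o(n)$ and $o(1)$ replaced by $\varepsilon n$ and $\varepsilon$.

The chain commutes with $Z\mapsto-Z$, so it induces a chain on the partitions $\{Z,-Z\}$. We mark the induced laws by a check.

**Theorem 3.2 (Rapid mixing in total variation).** *Suppose $\liminf nI/\log n>2$ and $T/(n^4I)\to\infty$. Then, in probability,*
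$$
\Pi(\{\pm Z^*\})\to1\qquad\text{and}\qquad\max_{Z_0}\|\check\nu_T-\check\Pi\|_{\rm TV}\to0.
$$

The signal condition is the threshold for exact recovery [1], and the theorem does not require $d=n^{o(1)}$. The scale $n^4I$ is the one obtained in [28] from a warm start.

**Proposition 3.1 (Slow mixing with known parameters).** *There are absolute constants $\lambda_0,C_0$ with the following property. In the setting of Theorem 3.1, let $\lambda\ge\lambda_0$ and replace $\Pi$ by $\Pi_\lambda$ in Algorithm 1. With probability tending to one there is an initial state from which, with probability at least $1-e^{-cn}$, we have $|\langle Z_t,Z^*\rangle|\le C_0/\lambda$ for all $t\le e^{cn}$.*

The proposition adapts an argument of Sellke [27] and is included for contrast.

The results have limits. They concern two communities and the prior of Section 2.2, whereas [28] allows any fixed number of communities and uses Beta priors. For three or more communities a related chain is slow [6]. Theorem 3.1 controls relative entropy per node, and we do not prove total variation mixing at constant $\lambda$.

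## 4 Proofs

Put
$$
Y=\frac{A-\frac dn(\mathbf 1\mathbf 1^T-\mathrm{Id})}{\sqrt d},\qquad W=Y-\mathbb E[Y\mid Z^*],\qquad e(Z)=\langle Z,YZ\rangle,\qquad M=\langle Z,Z^*\rangle.
$$
For both theorems we will work on events on which $|\langle Z^*\rangle|\le n^{-1/4}$ and $\max_Z|\langle Z,WZ\rangle|\le C$. Section 4.1 assumes these bounds. Every law $\nu$ of $Z$ is extended to a law of $(Z,\beta)$ by drawing $\beta$ from its posterior given $Z$.

### 4.1 Background on local stationarity

**Lemma 4.1.** *Uniformly in $Z$, we have $\log(1/\Pi(Z))\le Cn\lambda^2$, and with conditional probability at least $1-e^{-cn}$,*
$$
\lambda M^2-C\le\beta\le\frac{\lambda M^2+C}{1-\theta_0\langle Z\rangle^2}.\tag{3}
$$
*In the setting of Theorem 3.1, uniformly in $Z$ and in bounded $\beta$,*
$$
n^{-1}\log L(Z,\beta)=\beta e(Z)/2-\beta^2/4+o(1).\tag{4}
$$
*Consequently $\beta-\max\{1,e(Z)\}\to0$ in conditional probability.*

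*Proof.* For $x=\pm1$ we can write
$$
\frac{x}{(1+\theta x)(1-\frac dn(1+\theta x))}=c_1(x-c_2),\qquad c_1\asymp1,\quad 0\le c_2\le\theta.
$$
Therefore
$$
\partial_\beta\log L=c_1\sum_{i<j}(Z_iZ_j-c_2)\Big(W_{ij}+\frac{\lambda Z_i^*Z_j^*-\beta Z_iZ_j}n\Big)=\frac{c_1n}2\Big(\lambda M^2-\beta(1-c_2\langle Z\rangle^2)+O(1)\Big).
$$
This gives (3). Integrating from $\beta=0$ gives $e^{-Cn}\le\bar L\le e^{Cn\lambda^2}$, and hence the bound on $\Pi$. For (4), expand the logarithms to second order and use that there are $(1+o(1))nd/2$ edges. ∎

For $f=\nu/\Pi$ define
$$
\mathcal E_i(\nu)=\sum_Z\min\{\Pi(Z),\Pi(Z^{(i)})\}\Big(\sqrt{f(Z)}-\sqrt{f(Z^{(i)})}\Big)^2,\qquad\mathcal E=\sum_i\mathcal E_i.
$$
Let $\mathbb E_U$ and $\operatorname{Var}_U$ refer to $\Pi_\beta$ conditioned on the labels outside a set $U$. The next lemma is in the spirit of [17, 20].

**Lemma 4.2.** *(a) Both $\bar\nu_T$ and some $\nu_t$ with $t<T$ satisfy $\mathcal E\le Cn^2\lambda^2/T$.*

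*(b) Suppose $\operatorname{Var}_U\le C\sum_{i\in U}\mathbb E_U\operatorname{Var}_i$ for all $\beta$ in a set $\mathcal B$. Then every function $F(Z,\beta)$ satisfies*
$$
\big|\mathbb E_\nu[F-\mathbb E_UF;\ \beta\in\mathcal B]\big|\le C'\|F\|_\infty\Big(\sum_{i\in U}\mathcal E_i(\nu)\Big)^{1/2}.\tag{5}
$$
*The hypothesis always holds when $|U|=1$.*

*Proof.* (a) Let $P$ be the transition matrix. The relative entropy between the joint laws $\nu(a)P(a,b)$ and $(\nu P)(b)P(b,a)$ equals $D(\nu\|\Pi)-D(\nu P\|\Pi)$. It is at least the squared Hellinger distance
$$
\sum_{a,b}\Pi(b)P(b,a)\big(\sqrt{f(a)}-\sqrt{Pf(b)}\big)^2.
$$
Since $P(b,b)\ge\sum_{a\ne b}P(b,a)$, the triangle inequality bounds this below by $\mathcal E(\nu)/(4n)$. Sum over time, and use Lemma 4.1 and the convexity of $\mathcal E$.

(b) The expectation equals $\mathbb E_\Pi[(f-(\mathbb E_U\sqrt f)^2)(F-\mathbb E_UF);\mathcal B]$. By Cauchy–Schwarz its modulus is at most $4\|F\|_\infty\mathbb E_\Pi[\operatorname{Var}_U\sqrt f;\mathcal B]^{1/2}$. Finally $\mathbb E_\Pi\operatorname{Var}_i\sqrt f\le\mathcal E_i(\nu)$, because the integral over $\beta$ of a minimum is at most the minimum of the integrals. ∎

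### 4.2 Proof of Theorem 3.1

For $\beta>0$ and an integrable real random variable $h$ that is not almost surely zero, define
$$
\begin{gathered}
m=\tanh h,\quad u=1-m^2,\quad Q=\mathbb Em^2,\quad M=\mathbb Em,\quad s=\beta^2Q,\quad\mu=\beta\lambda M,\\
\tau=\frac{\mathbb E[(h-\mu)m-su]}{2Q},\qquad K=D\big(\operatorname{Law}(h)\,\|\,N(\mu,s)\big).
\end{gathered}\tag{6}
$$
The *TAP law* of $(\beta,h)$ is the law of $\big(m,(h+\beta^2(1-Q)m)/\beta\big)$. The *profile* of a vector $v\in[-1,1]^n$ is the empirical law of the pairs $(Z_i^*v_i,Z_i^*(Yv)_i)$. Given a sequence of data, a law is *attainable* if it is a subsequential weak limit of profiles. The attainable laws form a closed set.

Let $B_k(i)$ be the ball of radius $k$ about $i$ in the graph. Call $i$ *$k$-good* if this ball induces a tree and all its nodes have degree at most $2d$.

**Lemma 4.3.** *There are events $\mathcal G_n$ of probability tending to one such that every sequence of data in $\mathcal G_n$ has the following properties.*

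- *(E1) $|\langle Z^*\rangle|\le n^{-1/4}$, and for each fixed $k$ all but $o(n/d)$ nodes are $k$-good.*
- *(E2) $|\langle f,Yg\rangle|\le C\langle|f|\rangle^{1/2}+o(1)$, uniformly over $f,g\in[-1,1]^n$.*
- *(E3) Some $v\in[-1,1]^n$ satisfies $\langle v,Yv\rangle\ge2\langle v,v\rangle+c_0$, where $c_0=c_0(\lambda)>0$.*
- *(E4) If the TAP law of $(\beta,h)$ is attainable, then $K\le\tau^2Q/s$.*

Fix such a sequence of data. Call a sequence of laws $\nu$ *locally stationary* if $\mathcal E(\nu)\le Cn^{-1-\delta}$.

We probe a labeling $Z$ by running belief propagation from it. This is only a device for the proof. Put $\vartheta=\tanh J$ and $H=-J'\sum_iZ_i$. Starting from $m^0_{w\to i}=m_w^0=Z_w$, define
$$
h_i^{k+1}=H+\sum_{w\sim i}\operatorname{atanh}(\vartheta m^k_{w\to i}),\qquad m_i^{k+1}=\tanh h_i^{k+1},\qquad Q_k=\langle m^k,m^k\rangle.\tag{7}
$$
The message $m_{i\to j}^{k+1}$ is defined in the same way with the term $w=j$ omitted.

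**Lemma 4.4 (Dichotomy).** *Let $\nu$ be locally stationary. The triple consisting of $\beta$, $e(Z)$ and the empirical law of $(Z_i^*,Z_i,h_i^1,h_i^2,\dots)$ is tight under $\nu$. Every subsequential limit in distribution almost surely satisfies one of the following.*

- *(I) $\beta=1$, and $Q_k\le C/k$ for all $k\ge1$.*
- *(II) $\beta=e=\lambda$ and $|M|=Q_*$. As $k\to\infty$, $Q_k\to Q_*$ and the law of $Z^*h^k$ tends to $N(\pm\lambda^2Q_*,\lambda^2Q_*)$.*

**Lemma 4.5 (Instability).** *Alternative (I) has probability zero.*

**Lemma 4.6 (Entropy).** *Every locally stationary $\nu$ satisfies $\operatorname{Ent}_\nu(Z)\ge n\mathsf S_*-o(n)$.*

Lemmas 4.4–4.6 are proved in Sections 4.5–4.7, and Lemma 4.3 in Section 4.8.

*Proof of Theorem 3.1.* By Lemma 4.2, $\bar\nu_T$ and some $\nu_t$ with $t<T$ are locally stationary, whatever the initial state. Also $D(\nu_t\|\Pi)$ is nonincreasing in $t$. It suffices to prove the bounds for an arbitrary locally stationary $\nu$. Uniformity follows by taking a worst sequence of data and initial states.

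Lemmas 4.4 and 4.5 give $|M|\to Q_*$ in probability. Let $Z,Z'$ be independent samples from $\nu$. Lemma 4.7 below shows that $\langle Z-m^k,v\rangle\to0$ in $L^2(\nu)$, uniformly over deterministic $v\in[-1,1]^n$. Applying this twice gives
$$
|\langle Z,Z'\rangle|\le\sqrt{Q_kQ_k'}+o_P(1).
$$
Letting $k\to\infty$, we obtain $\mathbb E\langle Z,Z'\rangle^2\le Q_*^2+o(1)$. The risk in (b) equals $\mathbb E\langle Z,Z'\rangle^2-2\mathbb EM^2+1$, so (b) follows.

For (a), put
$$
\mathcal Z_\lambda=\sum_ZL(Z,\lambda),\qquad \bar{\mathcal Z}=\sum_Z\bar L(Z),\qquad X_n=\frac1n\log\mathcal Z_\lambda-\mathsf S_*-\frac{\lambda^2}4.
$$
Under $\nu$ we have $e(Z)\to\lambda$. By Lemma 4.1, both $n^{-1}\log L(Z,\lambda)$ and $n^{-1}\log\bar L(Z)$ tend boundedly to $\lambda^2/4$ in probability. Lemma 4.6 now gives, on $\mathcal G_n$,
$$
\frac{D(\nu\|\Pi_\lambda)}n\le X_n+o(1),\qquad\frac{D(\nu\|\Pi)}n\le X_n+\frac1n\log\frac{\bar{\mathcal Z}}{\mathcal Z_\lambda}+o(1).
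$$
In particular $X_n\ge-o(1)$ on $\mathcal G_n$.

The variable $n^{-1}\log L(Z^*,\lambda)$ has mean tending to $\lambda^2/4$ and variance tending to zero. Since $\mathcal Z_\lambda\ge L(Z^*,\lambda)$, the negative part of $X_n$ is uniformly integrable. By (1) and the identity
$$
\mathbb E\log\mathcal Z_\lambda=\operatorname{Ent}(Z^*\mid A)+\mathbb E\log L(Z^*,\lambda),
$$
we have $\mathbb EX_n\to0$. Hence $X_n\to0$ in probability. Finally, $\bar{\mathcal Z}/\mathcal Z_\lambda$ is a likelihood ratio with mean one, so it is at most $n$ with probability at least $1-1/n$. ∎

### 4.3 Proof of Theorem 3.2

Here $\lambda\to\infty$, and constants do not depend on $\lambda$. Since $d\gtrsim\log n$, Theorem 5.2 of [15] gives $\|W\|\le C$ with high probability.

Let $\eta_i=\sum_{j\ne i}(JA_{ij}-J')Z_j$ be the local field. Let $g_i$ be the value of $Z_i^*\eta_i$ at $(Z,\beta)=(Z^*,\lambda)$. Then $e^{-2g_i}$ is the likelihood ratio for flipping $Z_i^*$, so $\mathbb Ee^{-g_i}=e^{-(n-1)I/2}$. By Markov's inequality, with high probability,
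$$
\sum_ie^{-g_i}\le e^{-c\lambda^2}.\tag{8}
$$

We show that on these events $\mathcal E(\nu)=o(1/n)$ implies $\nu(\{\pm Z^*\})\to1$. This applies to $\Pi$ and, by Lemma 4.2, to some $\nu_t$ with $t<T$. The theorem follows because the distance to stationarity is nonincreasing. Note that $\sum_i\mathcal E_i(\nu)^{1/2}=o(1)$.

**Step 1: a second moment identity.** For $i\ne j$,
$$
JA_{ij}-J'=b\Big(W_{ij}+\frac{\lambda Z_i^*Z_j^*+a}n\Big),\qquad b=J\sqrt d,\quad a=\sqrt d\Big(1-\frac{nJ'}{dJ}\Big).
$$
Convexity of $\operatorname{atanh}$ gives $1-\theta^2\le nJ'/(dJ)\le1$. Hence $\beta\le b\le C\beta$ and $0\le a\le\beta$.

Put $u_i=1-\tanh^2\eta_i$ and $R=\sum_iZ_i^*(Z_i-\tanh\eta_i)$. Let $\partial_i$ be half the difference between the values at $Z_i=1$ and $Z_i=-1$. Then
$$
\mathbb E_i[(Z_i-\tanh\eta_i)R]=u_i\partial_iR,\qquad\partial_i\tanh\eta_j=(JA_{ij}-J')u_j+O\big((JA_{ij}-J')^2\big).
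$$
The squared couplings sum to $O(n\beta^2)$. So (5) gives, for any set $\mathcal B$,
$$
0\le n^{-1}\mathbb E_\nu[R^2;\beta\in\mathcal B]\le\mathbb E_\nu\big[C\beta^2-\beta\lambda\langle u\rangle^2;\beta\in\mathcal B\big]+o(1).\tag{9}
$$
As $\beta^2\le d=o(n)$, it follows that $M-\langle Z^*,\tanh\eta\rangle\to0$ in probability.

**Step 2: $|M|\to1$.** We may assume (3). Put $y=|\langle Z\rangle|$. Since $|M|\le1-y+o(1)$ and $y(1-y)/(1-\theta_0y^2)\le1/2$, we have $ay\le\frac23\lambda|M|+C$. Therefore
$$
\operatorname{sign}(M)Z_i^*\eta_i\ge b\big(\lambda|M|/3-C-|(WZ)_i|\big).
$$
Let $C_1$ be a large constant. If $\lambda|M|\ge C_1$, Step 1 gives $|M|\ge1-C/(\lambda|M|)-o_P(1)$. This forces first $|M|\ge1/2$ and then $|M|=1-o_P(1)$.

If $\lambda|M|<C_1$, then $\beta\le C_2$ and $\langle\eta,\eta\rangle\le C$, so $\langle u\rangle\ge c$. By (9) with $\mathcal B=[1,C_2]$, this event has probability $O(1/\lambda)$.

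**Step 3: exact recovery.** Let $k$ be the Hamming distance from $Z$ to $\{\pm Z^*\}$. Put $k_0=\lfloor\varepsilon n\rfloor$ for a small constant $\varepsilon$, and let $F=\min\{k,k_0\}$. If $k\ge k_0$, then $\sum_i(\mathbb E_iF-F)\le0$.

Suppose $k<k_0$ and, by symmetry, that $Z$ is close to $Z^*$. By (3), $|\beta-\lambda|\le C\varepsilon\lambda$, and so
$$
Z_i^*\eta_i\ge(1-C\varepsilon)g_i-C\varepsilon\lambda^2-C\lambda|(W(Z-Z^*))_i|.
$$
By (8) and $\|W(Z-Z^*)\|^2\le Ck$, the right side is at least $g_i/2$ for all but $Ck/\lambda^2$ nodes. Thus
$$
\sum_i(\mathbb E_iF-F)=\sum_i\frac1{1+e^{2Z_i^*\eta_i}}-k\le e^{-c\lambda^2}-\frac k2.
$$
By (5), the sum $\sum_i(\mathbb E_iF-F)$ has $\nu$-expectation $o(1)$. Hence $\nu(1\le k<k_0)\to0$, and Step 2 completes the proof. ∎

### 4.4 Preparations for the proofs of Lemmas 4.4–4.6

We return to the setting of Theorem 3.1. By (3) we may restrict all expectations to $\beta\le C$. Then $\vartheta=\beta/\sqrt d+O(J')$ and $J'=(1+O(d/n))\beta\sqrt d/n$. In each argument, "good" means $k$-good for a sufficiently large fixed $k$.

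By (E2), the coordinates of $Yf$ are uniformly integrable over $f\in[-1,1]^n$, and
$$
\big\langle|d^{-1}Af-\langle f\rangle|\big\rangle=o(1)\quad\text{uniformly over }f\in[-1,1]^n.\tag{10}
$$

Let $\mathbb T_U$ denote expectation after resampling $U$ from the Ising model with coupling $J$ on the edges and external field $H$. In this operation $H$ is held fixed as a parameter. We call this the *tree law*. For good $i$, the tree recursion gives $\mathbb T_{B_{k-1}(i)}Z_i=m_i^k$.

A *local function* at $i$ is a function of $\beta$, $H$ and the labels in a ball of fixed radius about $i$ that is bounded by $n^{o(1)}$ and is $n^{o(1)}$-Lipschitz in $H$.

**Lemma 4.7.** *Inequality (5) holds when $U$ is a ball of fixed radius about a good node, or the union of two disjoint nonadjacent such balls. If $\nu$ is locally stationary, $U_i=B_k(i)$ and the $F_i$ are local, then*
$$
\frac1n\sum_{i\ \rm good}\big|\mathbb E_\nu[F_i-\mathbb T_{U_i}F_i]\big|\le n^{-1+o(1)},\qquad\mathbb E_\nu\Big(\frac1n\sum_{i\ \rm good}(F_i-\mathbb T_{U_i}F_i)\Big)^2\le n^{-1+o(1)}.
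$$

*Proof.* We first show that on a tree of fixed depth, with degrees at most $2d$ and arbitrary fields, the variance inequality of Lemma 4.2(b) holds with a bounded constant.

Let the root $o$ have mean $\tanh h$ and local field $\eta_o$. Given $Z_o$, the field $\eta_o$ is a sum of independent terms, with variance $O(dJ^2)=O(1)$ and mean $h+O(1)$. Hence $\mathbb E\operatorname{sech}^2\eta_o\ge c\operatorname{sech}^2h$. For $g_0=\mathbb E[g\mid Z_o]$ this gives
$$
\operatorname{Var}g_0\le C\,\mathbb E\operatorname{Var}_og_0\le2C\big(\mathbb E\operatorname{Var}_og+\mathbb E\operatorname{Var}(g\mid Z_o)\big).
$$
Given $Z_o$ the subtrees are independent. Tensorization and induction on the depth prove the inequality.

The conditional law of $\Pi_\beta$ on $U$ has density $1+O(J'|U|^2)$ with respect to the tree law, and $J'|U|^2\le n^{-1+o(1)}$. So (5) applies. Each node lies in at most $n^{o(1)}$ balls with good centers. By Cauchy–Schwarz,
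$$
\frac1n\sum_{i\ \rm good}\Big(\sum_{j\in U_i}\mathcal E_j(\nu)\Big)^{1/2}\le n^{-1-\delta/2+o(1)}.\tag{11}
$$
Resampling $U_i$ changes $H$ by at most $n^{-1+o(1)}$, and the first bound follows.

For the second bound, expand the square. There are $n^{1+o(1)}$ pairs $(i,j)$ at bounded distance. For every other pair, the factor at $j$ depends on the labels in $U_i$ only through $H$. The same argument then applies to the product. ∎

### 4.5 Proof of Lemma 4.4

The following inequality, proved in Section 4.10, is what excludes spurious solutions.

**Lemma 4.8.** *Let $\lambda>1$. In the notation (6), suppose that*
$$
\mathbb E[hm]=s,\qquad\beta^2\mathbb Eu^2\le1,\qquad K\le\tau^2Q/s.
$$
*Then $\beta=\lambda$, $Q=|M|=Q_*$ and $h\sim N(\pm s,s)$.*

**Step 1: the TAP recursion.** For good $i$ and $k\ge1$, Taylor expansion gives
$$
m^k_{w\to i}=m_w^k-\vartheta(1-(m_w^k)^2)m_i^{k-1}+O(1/d).
$$
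Lemma 4.7 and (E1) give $\sqrt d\,\langle Z-m^k\rangle\to0$ in probability. Substitute these in (7) and use (10). With probability tending to one, at all but $o(n)$ nodes,
$$
h^1=\beta YZ+o(1),\qquad h^{k+1}=\beta Ym^k-\beta^2(1-Q_k)m^{k-1}+o(1).\tag{12}
$$
Together with (E2), this proves tightness and shows that $\mathbb E|h^k|\le C$ under the limiting empirical law.

**Step 2: Gaussian increments.** For $x\in\mathbb R$ and $t\ge0$, write $x\oplus t=x+tS+\sqrt t\,\xi$, where $S$ is a sign with mean $\tanh x$. Its law is $N(x,t)$ reweighted by $\cosh$, and $\mathbb E[S\mid x\oplus t]=\tanh(x\oplus t)$. We claim that in the limit, for $l>k\ge0$,
$$
(h^{k+1},h^{l+1})\ \overset{\rm law}=\ \big(h^{l+1}\oplus\beta^2(Q_k-Q_l)_+,\ h^{l+1}\big).\tag{13}
$$

Let $U=B_l(i)$, $a_w=m^k_{w\to i}$ and $\bar a_w=m^l_{w\to i}$. Under the tree law on $U$ with $i$ deleted, the $a_w$ are independent with means $\bar a_w$. Moreover
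$$
h_i^{k+1}-h_i^{l+1}=\vartheta\sum_w(a_w-\bar a_w)+O(d^{-1/2}).
$$
This sum is uniformly sub-Gaussian. By the central limit theorem it is within $o(1)$ in law of $N(0,t_i)$, where $t_i=\vartheta^2\sum_w\operatorname{Var}a_w$. The bounded variable $\hat t_i=\vartheta^2\sum_w(a_w^2-\bar a_w^2)$ has mean $t_i$ and variance $O(1/d)$.

Restoring $i$ reweights the law of $(a_w)$ by a multiple of
$$
\sum_{x=\pm1}e^{Hx}\prod_w(1+\vartheta xa_w)=2\cosh(h_i^{k+1})\prod_w(1-\vartheta^2a_w^2)^{1/2}.
$$
The last product is bounded above and below and is asymptotically constant. Also $\cosh(x+y)/\cosh x$ lies between $e^{-|y|}$ and $e^{|y|}$. For a smooth compactly supported $\varphi$, set
$$
F_i=\varphi(h_i^{k+1},h_i^{l+1})-\mathbb E_{S,\xi}\,\varphi\big(h_i^{l+1}\oplus(\hat t_i)_+,h_i^{l+1}\big).
$$
We have shown that $\mathbb T_UF_i=o(1)$, uniformly in $H$ and the boundary labels. By Lemma 4.7 the average of the $F_i$ tends to zero in probability. By (10), $\hat t_i=\beta^2(Q_k-Q_l)+o(1)$ at all but $o(n)$ nodes. A countable family of test functions gives (13).

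**Step 3: stability.** We now work with a fixed realization of the limit. By (13) and Jensen's inequality, $Q_k$ decreases to some $Q$. Then (13) shows that $h^k$ is Cauchy in $L^1$. Let $h$ be its limit, and put $m=\tanh h$, $u=1-m^2$ and $t_k=\beta^2(Q_k-Q)$. Then $h^{k+1}$ has the law of $h\oplus t_k$, so
$$
t_{k+1}=\beta^2\big(\mathbb E\tanh^2(h\oplus t_k)-Q\big).\tag{14}
$$
Since $h$ is finite, $t_0=\beta^2(1-Q)>0$. Strict Jensen's inequality gives $t_k>0$ for all $k$, while $t_k\to0$. Taylor expansion of (14) gives $t_{k+1}/t_k\to\beta^2\mathbb Eu^2$. We conclude that
$$
\beta^2\mathbb Eu^2\le1,\tag{15}
$$
which is Plefka's condition [24].

**Step 4: the likelihood equation.** Lemma 4.7 with $U_i=\{i\}$ gives $\mathbb E[Z\mid h^1]=\tanh h^1$. By (12) and the uniform integrability of $YZ$,
$$
\beta e=\mathbb E[h^1\tanh h^1]=\mathbb E[hm]+\beta^2(1-Q).
$$
Recall that $\beta=\max\{1,e\}$.

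If $e\le1$, then $\beta=1$ and $\mathbb E[hm]\le\mathbb Em^2$, which forces $h=0$. Now (14) reads $Q_{k+1}=\psi(Q_k)$, so $Q_k\le C/k$. This is (I).

If $e>1$, then $\beta=e$ and $\mathbb E[hm]=\beta^2Q$. Also $Q>0$ by (15). Letting $k\to\infty$ in (12) shows that the TAP law of $(\beta,Z^*h)$ is attainable. By (E4), Lemma 4.8 applies to this pair. Finally, Lemma 4.7 gives $\mathbb E[Z^*Z]=\mathbb E[Z^*m]$. This is (II). ∎

### 4.6 Proof of Lemma 4.5

We construct local functions whose covariance matrix is close to $(1+\beta^2)\mathrm{Id}-\beta Y$ under (I). This matrix is a version of the Bethe Hessian [26]. By (E3) it has a negative direction at $\beta=1$, which is impossible for a covariance.

Fix $k\ge2$. In this section $C$ does not depend on $k$. For good $i$, write
$$
U_i=B_{k-1}(i),\quad \mathbb T_i=\mathbb T_{U_i},\quad m_i=m_i^k,\quad u_i=1-m_i^2,\quad a_w=m^{k-1}_{w\to i}.
$$
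Under $\mathbb T_i$, the labels of $i$ and its neighbors have law proportional to $e^{HZ_i}\prod_w(1+\vartheta Z_iZ_w)(1+a_wZ_w)$. Define
$$
\epsilon_w=Z_w-\frac{a_w+\vartheta Z_i}{1+\vartheta a_wZ_i},\qquad c_w=\frac{\vartheta u_i(1-\vartheta^2a_w^2)}{(1-\vartheta^2)(1+\vartheta^2a_w^2-2\vartheta a_wm_i)},
$$
$$
\rho_i=Z_i-m_i-\sum_{w\sim i}c_w\epsilon_w.
$$
Given $Z_i$, the $\epsilon_w$ are independent and centered. Direct calculation gives $c_w\mathbb T_i\epsilon_w^2=\operatorname{Cov}_{\mathbb T_i}(Z_i,Z_w)$. Hence
$$
\mathbb T_i\rho_i=0,\qquad\mathbb T_i[\rho_iZ_i]=u_i,\qquad\mathbb T_i[\rho_iZ_w]=0.
$$
Let $V_i^w$ be $U_i$ without the branch through $w$. Since $Z_w$ takes only two values,
$$
\mathbb T_{V_i^w}\,\rho_i=0.\tag{16}
$$
The law $\mathbb T_{V_i^w}$ does not involve $a_w$. So (16) remains true if $a_w$ is replaced throughout the formula for $\rho_i$, including in $m_i$, by any number in $[-1,1]$.

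**Diagonal terms.** We have $\mathbb T_i\rho_i^2\le1+(1+o(1))\beta^2\deg(i)/d$.

**Distant pairs.** Suppose $\operatorname{dist}(i,j)>2k$ and put $U=U_i\cup U_j$. Let $S_i$ be the sum of the labels in $U_i$, and put $S=S_i+S_j$ and $H_0=H+J'S$. The exact conditional law on $U$ is the product tree law with field $H_0$, reweighted by $e^{-J'S^2/2}$.

By (16), $\mathbb T_i[S_i\rho_i]=u_i$. Differentiating $\mathbb T_i\rho_i=0$ in $H$ gives $\mathbb T_i[\partial_H\rho_i]=-u_i$. Expanding to first order in $J'$, we obtain
$$
\mathbb E_U[\rho_i\rho_j]=-J'\,\mathbb T_U\Big[\tfrac12S^2\rho_i\rho_j+S\,\partial_H(\rho_i\rho_j)\Big]+O(n^{-2+o(1)})=J'u_iu_j+O(n^{-2+o(1)}).
$$
By (5) and (11), the errors in passing to $\nu$ sum to $o(n)$ over all such pairs.

**Nearby pairs.** Suppose $1\le l=\operatorname{dist}(i,j)\le2k$. By Lemma 4.7 we may compute under the tree law on $B_{3k}(i)$, with a total error $n^{o(1)}$ over all such pairs.

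Let $w$ be the neighbor of $i$ toward $j$. Define $\rho_i^{(j)}$ by recomputing $a_w$ with the message sent from $j$ toward $i$ set to zero. If $l>k$, this changes nothing. With $\Delta_{ij}=\rho_i-\rho_i^{(j)}$,
$$
\rho_i\rho_j=\Delta_{ij}\Delta_{ji}+\Delta_{ij}\rho_j^{(i)}+\rho_i^{(j)}\rho_j.\tag{17}
$$

If $l\ge2$, then $\rho_j^{(i)}$ does not depend on the labels in $V_i^w$, and the same holds with $i$ and $j$ exchanged. By (16) the last two terms have mean zero.

If $l=1$, then $\rho_j^{(i)}$ depends on $V_i^j$ only through a term $O(\vartheta)Z_i$. So the second term in (17) has mean $O(\vartheta)\mathbb E|\Delta_{ij}|$. Likewise $\rho_i^{(j)}$ depends on $V_j^i$ only through the term $-c'Z_j$, where
$$
c'=\frac{\vartheta(1-(m^k_{i\to j})^2)}{1-\vartheta^2}=\vartheta u_i+O\big(\vartheta^2(|m_i|+\vartheta)\big).
$$
This coefficient does not depend on the labels in $U_j$. So the third term has mean $-\mathbb E[c'u_j]$.

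It remains to bound $\Delta_{ij}$. Let $\partial$ denote the derivative in $a_w$. We have
$$
\partial m_i=\vartheta u_i+O(\vartheta^3),\qquad\partial\epsilon_w=-1+O(\vartheta),\qquad c_z=\vartheta u_i\big(1+2\vartheta a_zm_i+O(\vartheta^2)\big),
$$
and the last expansion may be differentiated in $(a_z,m_i)$. The terms of order $\vartheta$ in $-\partial m_i-c_w\partial\epsilon_w$ cancel. Therefore
$$
|\partial\rho_i|\le C\vartheta\Big(|m_i|\,\Big|\vartheta\sum_{z\sim i}\epsilon_z\Big|+\vartheta\Big|\vartheta\sum_{z\sim i}a_z\epsilon_z\Big|+\vartheta\Big).
$$
The two normalized sums have bounded second moments under $\mathbb T_i$. Both sums and $m_i$ move by $O(\vartheta)$ as $a_w$ ranges over $[-1,1]$. Each step of (7) is $\vartheta/(1-\vartheta^2)$-Lipschitz in an incoming message. Hence, for $l\le k$,
$$
\mathbb T_i\Delta_{ij}^2\le C\vartheta^{2l}\big(m_i^2+o(1)\big)\big((m_j^{k-l})^2+o(1)\big).
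$$
Applying (10) $l$ times, the sum of the right side over good pairs at distance $l$ is at most $Cn\beta^{2l}Q_kQ_{k-l}+o(n)$.

**Conclusion.** Take $v$ from (E3) and set it to zero at the nodes that are not good. By (E2) this changes $\langle v,Yv\rangle$ by $o(1)$. Expand $\mathbb E_\nu(\sum_iv_i\rho_i)^2$. The leading off-diagonal terms are
$$
\sum_{i\ne j}(J'-\vartheta A_{ij})u_iv_iu_jv_j=-n\beta\langle uv,Y(uv)\rangle+o(n).
$$
By (E2), replacing $uv$ by $v$ costs $Cn\sqrt{Q_k}+o(n)$. All the estimates above remain valid after restriction to $\beta\le(1+\lambda)/2$. Thus
$$
0\le\mathbb E_\nu\Big[(1+\beta^2)\langle v,v\rangle-\beta\langle v,Yv\rangle+C\sqrt{Q_k}+CQ_k\sum_{l=1}^k\beta^{2l}Q_{k-l};\ \beta\le\frac{1+\lambda}2\Big]+o(1).
$$
In the limit of Lemma 4.4, the restriction selects alternative (I). We obtain
$$
0\le\mathbb P(\mathrm I)\Big(-c_0+\frac C{\sqrt k}+\frac{C\log k}k\Big).
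$$
Taking $k$ large gives $\mathbb P(\mathrm I)=0$. ∎

### 4.7 Proof of Lemma 4.6

We reveal the labels gradually, as in [2]. Let $R$ contain each node independently with probability $t$. Differentiating $\operatorname{Ent}(Z_R\mid R)$ in $t$ gives
$$
\operatorname{Ent}_\nu(Z)=\int_0^1\sum_i\operatorname{Ent}_\nu(Z_i\mid R,Z_{R\setminus\{i\}})\,dt.
$$

Run (7) with every message sent by a node $w\in R$ fixed at $Z_w$. Call the resulting fields $h^{k,R}$. Put $m_i^{k,R}=Z_i$ for $i\in R$ and $m_i^{k,R}=\tanh h_i^{k,R}$ otherwise. Conditioning further on $\beta$ and on the labels outside $B_{k-1}(i)$ can only reduce entropy. The conditional entropy of a sign is uniformly continuous in the total variation distance of the joint law. By (5) and (11), the integrand is therefore at least
$$
n\,\mathbb E\langle\mathsf h(h^{k,R})\rangle-o(n).
$$

Step 2 of Section 4.5 applies with $a_w$ replaced by the modified messages. Indeed, with $i$ deleted they are still independent conditional means of $Z_w$ with expectations $\bar a_w$, and the reweighting formula is unchanged. So (13) holds with $h^{k+1,R}$ in place of $h^{k+1}$ and $r_k=\langle m^{k,R},m^{k,R}\rangle$ in place of $Q_k$. It also holds for the empirical law over $i\notin R$, because Lemma 4.7 allows deterministic weights and $R$ is independent of $(Z,\beta)$.

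Let $l\to\infty$ and use (II). If $|h|$ has the law of $|N(\gamma,\gamma)|$, then $|h\oplus t'|$ has the law of $|N(\gamma+t',\gamma+t')|$. By induction, $|h^{k+1,R}|$ has limiting law $|N(\lambda^2r_k,\lambda^2r_k)|$, where
$$
r_0=1,\qquad r_{k+1}=t+(1-t)\psi(\lambda^2r_k)\ge Q_*.
$$
By strict concavity, $r_k$ decreases to the unique positive fixed point $r(t)$. This is smooth in $t$, with $r(0)=Q_*$ and $r(1)=1$. Fatou's lemma gives
$$
\liminf\frac1n\operatorname{Ent}_\nu(Z)\ge\int_0^1\mathsf S(\lambda^2r(t))\,dt.
$$
The function $\Phi(t,r)=(1-t)\mathsf S(\lambda^2r)-\lambda^2(1-r)^2/4$ satisfies $\partial_r\Phi(t,r(t))=0$. Hence the integral equals $\Phi(0,Q_*)-\Phi(1,1)=\mathsf S_*$. ∎

### 4.8 Bounding the probability of events

Let $Y^g=\lambda Z^*Z^{*T}/n+G$, where $G$ is a GOE matrix with off-diagonal variance $1/n$. We compare $Y$ with $Y^g$ by the Lindeberg method [8].

**Lemma 4.9.** *Let $v$ range over a set of size at most $(3d)^n$. Suppose the first three derivatives of $\mathcal H(v,Y)$ in each entry of $Y$ are bounded by a constant. Then, given $Z^*$, both $\min_v\mathcal H(v,Y)$ and $\min_v\mathcal H(v,Y^g)$ are within $o_P(n)$ of the same deterministic number.*

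*Proof.* Put $a=d^{1/8}$ and $\Phi=-a^{-1}\log\sum_ve^{-a\mathcal H}$. Then $\Phi$ is within $o(n)$ of the minimum, and its first three derivatives are $O(1)$, $O(a)$ and $O(a^2)$. The off-diagonal entries of $Y$ and $Y^g$ have equal means. The differences of their variances, and their centered third absolute moments, are $O(1/(n\sqrt d))$. Replacing them one at a time changes $\mathbb E\Phi$ by $O(a^2n/\sqrt d)=o(n)$. The diagonal contributes $O(\sqrt n)$. The Efron–Stein inequality gives $\operatorname{Var}\Phi=O(n)$ in both models. ∎

**Lemma 4.10.** *Fix $\beta,\gamma>0$. For a diagonal matrix $\Lambda$ with entries in $[0,1]$, put $\bar u=\operatorname{tr}\Lambda$ and $B=\mathrm{Id}+\beta^2\bar u\Lambda-\beta\Lambda^{1/2}G\Lambda^{1/2}$. With probability tending to one, uniformly in $\Lambda$,*
$$
\operatorname{tr}\log(|B|+\gamma)\le\log(1+\gamma)+\beta^2\bar u^2/2+o(1).
$$

*Proof.* Fix $\Lambda$, and write $B_t$ for the matrix with $\beta^2$ replaced by $t\le\beta^2$. Apply the Sudakov–Fernique inequality to the processes $x^TGx$ and $2\|x\|\,\xi^Tx/\sqrt n$, with $x=\Lambda^{1/2}y$ and $\|y\|=1$. It gives
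$$
\mathbb E\max_y\big(\sqrt t\,x^TGx-t\bar u\|x\|^2\big)\le\max_{r\ge0}\big(2\sqrt{t\bar u}\,r-t\bar ur^2\big)+o(1)\le1+o(1).
$$
By Gaussian concentration, the least eigenvalue of $B_t$ is at least $-o(1)$ with high probability.

Let $\ell$ be a smooth function with bounded derivatives that equals $\log(x+\gamma)$ for $x\ge-\gamma/2$. Put $g_t=\operatorname{tr}(\Lambda\ell'(B_t))$. Gaussian integration by parts and the resolvent identity give
$$
\frac d{dt}\mathbb E\operatorname{tr}\ell(B_t)=\mathbb E\big[\bar ug_t-g_t^2/2\big]+o(1)\le\bar u^2/2+o(1).
$$
Integrating proves the bound in expectation, uniformly in $\Lambda$.

The function $\operatorname{tr}\log(|B|+\gamma)$ is $O(n^{-1/2})$-Lipschitz in $G$ for the Frobenius norm. A deviation of size $\varepsilon$ therefore has probability at most $2e^{-c\varepsilon^2n^2}$. A union bound over a grid of mesh $1/n$ for the entries of $\Lambda^{1/2}$ finishes the proof. ∎

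**Lemma 4.11.** *If $K>\tau^2Q/s$ in (6), then the TAP law of $(\beta,h)$ has a weak neighborhood which, with probability tending to one, contains no profile formed with $Y^g$.*

*Proof.* By symmetry take $Z^*=\mathbf 1$. Put $b=\beta^2(1-Q)$ and, for $x\in\mathbb R^n$,
$$
F(x)=x+b\tanh x-\mu\mathbf 1-\beta G\tanh x.
$$
Let $\mathcal A$ consist of the $x$ with $\|x\|\le(3\beta+b+|\mu|+1)\sqrt n$ whose empirical law is within bounded Lipschitz distance $\omega$ of the law of $h$. Define the smoothed count
$$
\mathcal N=\int_{\mathcal A}(2\pi\eta^2)^{-n/2}e^{-\|F(x)\|^2/2\eta^2}\,dx.
$$

*Upper bound.* Put $v=\tanh x$. The expected integrand is the density at $x+bv-\mu\mathbf 1$ of a centered Gaussian vector with covariance $(\beta^2\langle v,v\rangle+\eta^2)\mathrm{Id}+\beta^2vv^T/n$. On $\mathcal A$, the averages $\langle v\rangle$, $\langle v,v\rangle$ and $\langle x,v\rangle$ are uniformly close to their values for $h$, by the norm bound. Since $\mathbb E[(h-\mu)m]=Q(2\tau+b)$, this density is at most the $N(\mu,s)^{\otimes n}$ density of $x$ times
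$$
\exp n\Big(-\frac{bQ(2\tau+b)}s-\frac{b^2Q}{2s}+\frac{Q(\tau+b)^2}s+\varepsilon'\Big)=\exp n\Big(\frac{\tau^2Q}s-\frac{\beta^2(1-Q)^2}2+\varepsilon'\Big).
$$
Here $\varepsilon'\to0$ as $\omega,\eta\to0$. By Sanov's theorem and lower semicontinuity of relative entropy, there is $c_1>0$ such that, for all small $\omega,\eta$ and large $n$,
$$
\mathbb E\mathcal N\le\exp\big(-n[\beta^2(1-Q)^2/2+2c_1]\big).\tag{18}
$$

*Lower bound.* Suppose $\|G\|\le3$ and the profile of some $v$ lies in a small neighborhood of the TAP law. Put $x^0=\beta Gv+\mu\mathbf 1-bv$. Given $\varepsilon>0$, we can choose the neighborhood so that $\|v-\tanh x^0\|\le\varepsilon\sqrt n$ and the empirical law of $x^0$ is within $\varepsilon$ of the law of $h$. Then $\|F(x^0)\|\le C\varepsilon\sqrt n$.

Let $\Lambda=\operatorname{diag}(\operatorname{sech}^2x^0)$ and $V=\beta G-\beta^2\bar u\,\mathrm{Id}$, so that $B=\mathrm{Id}-\Lambda^{1/2}V\Lambda^{1/2}$. Up to $O(\varepsilon)$ in operator norm, the Jacobian of $F$ at $x^0$ is $\mathrm{Id}-V\Lambda$. For $0<\gamma<1$ and with $\operatorname{sign}0=1$, define
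$$
\Gamma=\mathrm{Id}+V\Lambda^{1/2}(B+\gamma\operatorname{sign}B)^{-1}\Lambda^{1/2},\qquad\alpha=\operatorname{tr}\frac\gamma{|B|+\gamma}.
$$
Then $\|\Gamma\|\le C/\gamma$. Multiplication and Sylvester's determinant identity give
$$
(\mathrm{Id}-V\Lambda)\Gamma=\mathrm{Id}-V\Lambda^{1/2}\frac\gamma{|B|+\gamma}\Lambda^{1/2},\qquad|\det\Gamma|\ge\frac{(1-\gamma)^n}{\det(|B|+\gamma)}.
$$

The substitution $x=x^0+\eta\Gamma\xi$ gives
$$
\mathcal N=|\det\Gamma|\ \mathbb E_\xi\Big[\mathbf 1_{\mathcal A}(x)\exp\Big(\frac{\|\xi\|^2-\|F(x)/\eta\|^2}2\Big)\Big].
$$
Each coordinate of $\Gamma\xi$ is Gaussian with variance at most $C/\gamma^2$. So the Taylor remainder of $F$ has mean squared norm at most $Cn\eta^4/\gamma^4$. For small $\eta$ and $\varepsilon$, with probability at least $1/2$ we have $x\in\mathcal A$, $\|\xi\|\le2\sqrt n$ and
$$
\|F(x)/\eta-\xi\|\le C\big(\sqrt\alpha+\eta/\gamma^2+\varepsilon/\eta\big)\sqrt n.
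$$
By concavity of the logarithm,
$$
\operatorname{tr}\log(|B|+\gamma)\le\operatorname{tr}\log(|B|+\sqrt\gamma)-\frac\alpha2\log\frac1\gamma.
$$
Apply Lemma 4.10 with $\sqrt\gamma$, and use $C\sqrt\alpha-\frac\alpha2\log\frac1\gamma\le C'/\log\frac1\gamma$. We get
$$
\frac1n\log\mathcal N\ge-\frac{\beta^2(1-Q)^2}2-C\Big(\frac1{\log(1/\gamma)}+\frac\eta{\gamma^2}+\frac\varepsilon\eta\Big)-o(1).
$$
Choose $\gamma$, then $\eta$, then $\varepsilon$, so that the error is less than $c_1$. By (18) and Markov's inequality, this lower bound has probability tending to zero. ∎

*Proof of Lemma 4.3.* The probability that a node is not $k$-good is at most $(Cd)^ke^{-cd}+(Cd)^{2k+1}/n=o(1/d)$. With Markov's and Chebyshev's inequalities this gives (E1).

For (E2), take $f\in\{-1,0,1\}^n$ and $g\in\{\pm1\}^n$. The variable $f^TYg$ has mean and variance $O(n\langle|f|\rangle)$ and independent summands of size $O(d^{-1/2})$. Bernstein's inequality and a union bound over $6^n$ pairs give (E2) for these vectors. The general case follows by convexity in $g$, and by decomposing $f$ into level sets and using Jensen's inequality.

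For (E3), the largest eigenvalue of $Y^g$ tends to $\lambda+1/\lambda>2$ [4]. The component of its eigenvector orthogonal to $Z^*$ has a uniformly random direction. Normalize the eigenvector to length $\sqrt n$, truncate its coordinates at a large constant, and divide by that constant. This proves (E3) for $Y^g$. By (E2) and its Gaussian analogue, rounding $v$ to a grid of mesh $1/\lceil d\rceil$ changes $Yv$ by $o(n)$ in $\ell^1$ norm. Lemma 4.9 with $\mathcal H=2\|v\|^2-v^TYv$ transfers (E3) to $Y$.

For (E4), consider a TAP law with $K>\tau^2Q/s$. The neighborhood in Lemma 4.11 contains one of the form
$$
\Big\{\varrho:\ \sum_{a\le N}\Big(\int\varphi_a\,d\varrho-y_a\Big)^2<2\varepsilon\Big\},
$$
where the $\varphi_a$ are smooth and compactly supported and the $y_a$ are their integrals under the TAP law. Apply Lemma 4.9 to $n$ times this sum, evaluated at the profile of a grid vector. With high probability, no profile formed with $Y$ lies in the smaller neighborhood with $\varepsilon$ in place of $2\varepsilon$. By separability, countably many such neighborhoods cover all the TAP laws in question. A diagonal choice over the countably many requirements defines $\mathcal G_n$. ∎

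### 4.9 Proof of Proposition 3.1

We use Theorem 3 of Dandi, Gamarnik and Zdeborová [9], in the form stated in [27]. There is $\gamma>0$ such that for every $\varepsilon>0$, with high probability, some $Z$ satisfies $Z_i(GZ)_i\ge2\gamma$ for all but $\varepsilon n$ nodes. By the sign symmetry of $G$, a uniformly chosen such $Z$ has $\langle Z,Z^*\rangle=o_P(1)$.

Apply Lemma 4.9 to $\sum_i\varphi(Z_i(YZ)_i)+n\langle Z,Z^*\rangle^2$, where $\varphi$ is smooth and lies between the indicators of $(-\infty,\gamma]$ and $(-\infty,3\gamma/2]$. We obtain $Z_0$ with $\langle Z_0,Z^*\rangle^2\le2\varepsilon$ and $Z_{0,i}(YZ_0)_i\ge\gamma$ for all but $2\varepsilon n$ nodes.

Put $\alpha=\gamma/(4\lambda)$. Bernstein's inequality and a union bound show that $|\langle f,Wf\rangle|\le C\alpha^{3/2}\sqrt{\log(1/\alpha)}+o(1)$ for all $f\in\{-1,0,1\}^n$ with $\lfloor\alpha n\rfloor$ nonzero entries, where $C$ is absolute. By this and (E2), every $Z$ at Hamming distance $\lfloor\alpha n\rfloor$ from $Z_0$ satisfies
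$$
e(Z)-e(Z_0)\le-4\gamma\alpha+4\lambda\alpha^2+C\alpha^{3/2}\sqrt{\log(1/\alpha)}+C_\lambda\sqrt\varepsilon+o(1)\le-2\gamma\alpha,
$$
provided $\lambda$ is large and $\varepsilon$ is small given $\lambda$. By (4), this sphere has mass at most
$$
\Pi_\lambda(Z_0)\exp\big(n\alpha[1+\log(1/\alpha)-\lambda\gamma]+o(n)\big)\le\Pi_\lambda(Z_0)e^{-2cn}.
$$
By reversibility, the chain started at $Z_0$ is on the sphere at any given time with probability at most $e^{-2cn}$. It must hit the sphere to leave the ball, and inside the ball $|M|\le2\alpha+\sqrt{2\varepsilon}$. A union bound over time completes the proof. ∎

### 4.10 Proof of Lemma 4.8

Replacing $h$ by $-h$, we may assume $M\ge0$. Since $\mathbb E[hm]=s$,
$$
2\tau Q=sQ-\mu M.\tag{19}
$$
Let $\phi$ be the density of $N(\mu,s)$. We use the variational bound $K\ge\mathbb Eg(h)-\log\int e^g\phi$. Put $T=h-\tau m$, so that $T'=1-\tau u$. For every real $\tau$,
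$$
\phi(T)=\phi(h)\exp\Big(\frac\tau s(h-\mu)m-\frac{\tau^2m^2}{2s}\Big),\qquad\int\phi(T)T'\,dh=1.\tag{20}
$$

If $\tau=0$, then $K=0$ and $h\sim N(\mu,s)$. The expectation of $h\tanh h$ is strictly increasing in $\mu\ge0$, and integration by parts shows that it equals $s$ at $\mu=s$. So $\mu=s$ and $M=Q$. This gives $\beta=\lambda$ and $Q=Q_*$, as required.

If $\tau<0$, take $e^g=\phi(T)T'/\phi(h)$. Since $\log(1+x)>x-x^2/2$ for $x>0$, and $\mathbb Eu^2\le Q/s$,
$$
K>\frac{2\tau^2Q}s-\frac{\tau^2Q}{2s}-\frac{\tau^2}2\mathbb Eu^2\ge\frac{\tau^2Q}s,
$$
a contradiction.

It remains to exclude $\tau>0$. Put $\zeta=\tau/s$ and $\kappa=\mu/s$. By (19), $0<\zeta\le1/2$ and $\kappa M=(1-2\zeta)Q$. Using $M\le\sqrt Q$, then $\mu\ge\beta M$, then Jensen's inequality, we get
$$
\kappa\ge(1-2\zeta)\sqrt Q,\qquad\kappa^2\ge(1-2\zeta)/\beta,\qquad\beta(1-Q)\le1.\tag{21}
$$

Take $g=\frac\tau s(h-\mu)m-\tau u-\frac{\tau^2}sm^2$, for which $\mathbb Eg=\tau^2Q/s$. We reach a contradiction by showing that $\int e^g\phi<1$. Put
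$$
y=\frac{\tau^2}{2s},\qquad \tau'=\tau-y=\tau(1-\zeta/2),\qquad \chi(x)=\frac{2(e^{-x}-1+x)}{x^2}\le1\quad(x>0).
$$
By (20),
$$
e^y\int e^g\phi=\int\phi(T)e^{-\tau'u}dh=1+y\,\mathcal I,\qquad\mathcal I=\int\phi(T)\big[s(1-\zeta/2)^2\chi(\tau'u)u^2+u\big]dh.
$$
Since $1+y+y^2/2<e^y$, it suffices to prove
$$
\mathcal I\le1+y/2=1+s\zeta^2/4.\tag{22}
$$

**Case 1: $s\le2$.** Put $\epsilon=2\zeta$, so that $\tau\le\epsilon\le1$. By (21), $\beta>2$ would give $Q>1/2$ and $s>2$. So $\beta\le2$ and $\kappa^2\ge(1-\epsilon)/2$.

For $h>0$ define
$$
\phi_0=\phi(T)+\phi(-T)\propto e^{-T^2/2s}\cosh\kappa T,\qquad r=\frac mh,\qquad k=\frac{\kappa\tanh\kappa T}m.
$$
Differentiation gives
$$
\frac{(\phi_0m^2/h)'}{\phi_0}=u^2-(r-u)^2-\frac{T'm^2}s+T'm^2r(\zeta+k).\tag{23}
$$
The right side therefore has integral zero against $\phi_0$ on $(0,\infty)$. By (20), $(\mathcal I-1-s\zeta^2/4)/s$ is the integral against $\phi_0$ of
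$$
(1-\zeta/2)^2\chi(\tau'u)u^2+\zeta u^2-\frac{\zeta^2}4T'-\frac{T'm^2}s\ \le\ u^2-\frac{\zeta^2}4T'(1-u^2)-\frac{T'm^2}s.
$$
Here we used $\chi(x)\le1-x/4$ on $[0,1]$ and $(1-\zeta/2)^3\ge\zeta^2$. Subtract (23) and use $1-u^2\ge m^2r$. Then (22) follows from the two pointwise inequalities
$$
(r-u)^2\le m^4r/2,\qquad2T'(\zeta+k+\zeta^2/4)\ge m^2.\tag{24}
$$

The first says that $0\le m-hu\le\sqrt{m^5h/2}$. Both expressions vanish at zero, and $(m-hu)'=2hmu$. Comparing derivatives, with $x=h/m$, it suffices to show that $4\sqrt2\,x^{3/2}\le5x+1/u$. Lazarević's inequality $(\sinh h/h)^3\ge\cosh h$ [14] gives $1/u\ge x^3$. The arithmetic-geometric mean inequality gives $5x+x^3\ge4(5/3)^{3/4}x^{3/2}$, and $(5/3)^3>4$.

For the second, concavity of $\tanh$ and its subtraction formula give
$$
2k\ge(1-\epsilon)\frac{\tanh T}m\ge\frac{(1-\epsilon)^2}{1-\epsilon m^2}.
$$
So $2(\zeta+k)\ge1-\omega$, where $\omega=\epsilon(1-\epsilon)u/(1-\epsilon+\epsilon u)$. Also $T'\ge1-\epsilon u$, and
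$$
(1-\epsilon u)(1-\omega+\epsilon^2/8)-m^2=(1-\epsilon)u+(1-\epsilon u)(\epsilon^2/8-\omega).
$$
It therefore suffices to show that $\omega\le(1-\epsilon)u+\epsilon^2/8$. If $\epsilon\le1/2$, then $\omega\le\epsilon u\le(1-\epsilon)u$. If $\epsilon\ge1/2$, then
$$
\omega\le\tfrac12\sqrt{\epsilon(1-\epsilon)u}\le(1-\epsilon)u+\epsilon/16\le(1-\epsilon)u+\epsilon^2/8.
$$
This proves (24).

**Case 2: $s\ge2$.** Put $\sigma=\sqrt s$, $w=2\tau/\sigma$, $z=\sigma-w\ge0$ and $a=\mu/\sigma$. By (21), $s(1-Q)^2\le Q$. Hence $Q\ge1/2$, and $a\ge\sqrt Q\,z\ge z/\sqrt2$.

We first bound $w$. The test function $g_1=2\tau(h-\mu)m/s$ satisfies $\int e^{g_1}\phi\le2e^{2\tau^2/s}$, because $|m|\le1$. By (19), $\mathbb Eg_1\ge4\tau^2/s$. So $2\tau^2/s-\log2\le K\le\tau^2/s$, which gives $w\le2\sqrt{\log2}<5/3$.

For (22) it suffices to prove
$$
\int\phi(T)\big[(\sigma-w/4)^2u^2+u\big]dh\le1+w^2/16.\tag{25}
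$$
Note that $\int u\,dh=2$, $\int u^2dh=4/3$ and $\sqrt{2\pi}>5/2$. The even part of $\phi(T)$ is at most $N(a)/(\sqrt{2\pi}\sigma)$, where
$$
N(a)=\sup_te^{-(a^2+t^2)/2}\cosh at.
$$
For $a\le1$ we have $N(a)=e^{-a^2/2}$. Moreover $N$ is nonincreasing, because a maximizer satisfies $t=a\tanh at$ and there the derivative in $a$ is nonpositive. Thus (25) holds whenever $N(a)B\le\frac52(1+w^2/16)$, where
$$
B=\frac{\frac43(\sigma-w/4)^2+2}\sigma=\frac{3\sigma}4+\frac z2+\frac{2+z^2/12}\sigma=\frac{4z}3+\frac{2w}3+\frac{2+w^2/12}{z+w}.
$$

*(i) $z\le\sqrt2$.* Here $N(a)\le e^{-z^2/4}$. It suffices to show that $\frac52(1+z^2/4+(\sigma-z)^2/16)-B\ge0$. Use $z^2/(12\sigma)\le z^2/16$ and minimize over all real $z$. The difference is at least
$$
\frac52+\frac{5\sigma^2}{32}-\frac{3\sigma}4-\frac2\sigma-\frac{(8+5\sigma)^2}{736}\ \ge\ 2.41-0.86\sigma+0.12\sigma^2-\frac2\sigma.
$$
The right side exceeds $0.01$ at $\sigma=\sqrt2$. Its derivative is $0.24\sigma+2/\sigma^2-0.86\ge3(0.0288)^{1/3}-0.86>0$.

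*(ii) $\sqrt2\le z\le2$.* Here $N(a)\le e^{-1/2}$. For fixed $w$, $B$ is increasing in $z$ on this range. Hence
$$
B\le\frac{11}3+\frac{2w}3\le4.12\Big(1+\frac{w^2}{16}\Big),
$$
where the last step is a quadratic inequality with negative discriminant. Since $4.12<\frac52\sqrt e$, this suffices.

*(iii) $z\ge2$.* Now $s\ge4$, so $Q\ge9/16$ and $a\ge a_0:=3z/4$. The tangent line bound for a quadratic gives
$$
\sqrt{2\pi}\,\sigma\,\phi(T)\le e^{a_0T/\sigma-a_0^2/2}.
$$
We have $|T|\le|h|+(\tau-2)_+$ and $a_0/\sigma\le3/4$. Since $w\le5/3$,
$$
\frac{a_0(\tau-2)_+}\sigma\le\frac{5z}8-\frac{3z}{2(z+5/3)}\le\frac{5z}8-\frac9{11}.
$$
The bound $\cosh(3h/4)\le\frac7{16}+\frac9{16}\cosh h$ gives
$$
\int u\cosh(3h/4)\,dh<\frac83,\qquad\int u^2\cosh(3h/4)\,dh<\frac32.
$$
After symmetrizing in $h$, the left side of (25) times $\sqrt{2\pi}$ is therefore at most
$$
\exp\Big(-\frac{9z^2}{32}+\frac{5z}8-\frac9{11}\Big)\Big(\frac{3z}2+\frac{3w}4+\frac43\Big).
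$$
This is decreasing in $z\ge2$. At $z=2$ the exponent is $-61/88<-\log2$. So the expression is at most $\frac{13}6+\frac{3w}8\le\frac52(1+w^2/16)$.

This proves (25), and the lemma follows. ∎
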